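\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\diff}{\,\mathrm d}
\newcommand{\Trim}{\textsc{Trim}}
\newcommand{\Fit}{\textsc{Fit}}
\newcommand{\Dir}{\textsc{Direction}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\err}{err}

\title{Optimal error rates for the robust learning\\ of quadratic threshold functions}
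\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When an adversary corrupts a fraction $\eta$ of the training data, no classifier can be guaranteed an error of smaller order than $\eta$. We study this problem for thresholds of arbitrary quadratic polynomials under the Gaussian distribution on $\R^n$. We show that error $C\eta+\eps$, with an absolute constant $C$, is attainable in time polynomial in $n$ and $1/\eps$. The previous bound was of order $\eta^{1-c}$, even when only labels are corrupted. This settles the degree-two case of a question of Diakonikolas, Kane, Kontonis, Liu and Zarifis. The proof tilts the Gaussian measure onto the decision boundary and represents the target there as a weighted sum of chi-squared variables. Its spectrum either yields matching upper and lower margin bounds, or exposes a linear form that is informative about the label.
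\end{abstract}

\section{Introduction}\label{sec:intro}

Robust learning asks how much accuracy a classifier must lose when part of its training data is wrong. In the nasty noise model of Bshouty, Eiron and Kushilevitz~(2002)~\cite{BEK}, an adversary inspects the sample and replaces a fraction $\eta$ of the labelled points. The agnostic model, in which the best classifier of a given class errs with probability $\opt$, is essentially the special case where only labels change. For classes of finite VC dimension, an error of order $\eta$ is statistically attainable and is in general unavoidable. The difficulty is computational.

The standard test case is the class of thresholds of polynomials of degree $d$ under the Gaussian distribution on $\R^n$. Polynomial regression reaches the agnostic error $\opt+\eps$ in time $n^{\mathrm{poly}(d/\eps)}$, see Kalai, Klivans, Mansour and Servedio~(2008)~\cite{KKMS} and the recent refinement by Pesenti, Slot and Wiedmer~(2026)~\cite{PSW}. A superpolynomial cost is unavoidable for this guarantee, both for statistical query algorithms~\cite{DKPZ} and under cryptographic assumptions~\cite{DKR}. For algorithms that are polynomial in $n$ and $1/\eps$, the natural goal is therefore a constant multiple of the noise rate.

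For $d=1$ this goal was reached by Awasthi, Balcan and Long~(2017)~\cite{ABL} for halfspaces through the origin, and by Diakonikolas, Kane and Stewart~(2018)~\cite{DKS} for all halfspaces. For $d\ge2$ the latter authors obtained error $\eta^{1/(d+1)}$ up to logarithmic factors. Diakonikolas, Kane, Kontonis, Liu and Zarifis~(2024)~\cite{DKKLZ} improved this to $O_{c,d}(\eta^{1-c})$ for every $c>0$ and left open whether $O_d(\eta)$ is possible. Diakonikolas, Iakovidis, Kane and Ma~(2026)~\cite{DIKM} use Gaussian partitions to reach $(1+c)\opt+\eps$ for polynomials of a few linear forms, at a cost that grows with the number of forms. A general quadratic depends on $n$ of them.

In this paper we answer the question of \cite{DKKLZ} for $d=2$. Every quadratic threshold function can be learned under nasty noise to error $C\eta+\eps$ in time polynomial in $n$ and $1/\eps$ (Theorem~\ref{thm:main}). We make no assumption on the rank, the conditioning or the class probabilities. In the agnostic model the error is $C\opt+\eps$, and the Gaussian marginal may be unknown (Corollary~\ref{cor:agnostic}). The case $d\ge3$ is not covered by our method.

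A constant factor leaves no room for losses near the decision boundary. What is needed is a margin condition with exponent one, in the sense of Mammen and Tsybakov~(1999)~\cite{MT}, together with a converse. Our starting point is the work of Meng and Rei\ss~(2026)~\cite{MR} on Ornstein--Uhlenbeck paths. They derive the margin condition for a quadratic log-likelihood ratio from its spectrum. They write the statistic as a weighted sum of independent chi-squared variables, separate the leading weight from the others, and obtain a density bound of the form $C/x$. They also show that an indefinite form of rank two violates the condition by a logarithm.

We apply this spectral approach to an arbitrary quadratic, after an exponential tilt that moves the decision boundary into the bulk of the measure. If the tilted spectrum is \emph{regular}, we obtain two-sided margin bounds, and these make a robust moment iteration converge to error $O(\eta)$. If it is not, separating the large eigenvalues from the others shows that some linear form carries a constant amount of information about the label. Such a form can be found from corrupted data. We then observe it at the test point with Gaussian noise. The posterior is again Gaussian, the target is again quadratic, and the uncertainty about the label has dropped by a constant factor. The local noise rate is a martingale along this process, so the constant $C$ is paid only once.

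Several other ingredients have known origins. Restricting a polynomial to random circles is the method of Kane~(2011)~\cite{Kane}. Conditioning on noisy linear observations is a discrete form of the stochastic localization of Eldan~(2013)~\cite{Eldan}, as interpreted by El Alaoui and Montanari~(2022)~\cite{EM}. Our measure of uncertainty is the splitting criterion of Kearns and Mansour~(1999)~\cite{KM}. Spectral trimming is standard in robust statistics~\cite{ABL,DKKLMS,ZJS}, and the recovery of a threshold function from its low-degree moments goes back to the Chow parameter problem~\cite{DDFS,DKS}.

Section~\ref{sec:setting} sets up the model and the spectral representation. Section~\ref{sec:regular} treats regular targets, and Section~\ref{sec:general} gives the classifier and the main theorem. The proofs are in Section~\ref{sec:proofs}, and two auxiliary lemmas are in the appendix.

\section{The robust classification problem}\label{sec:setting}

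\subsection{The contamination model}
Let $\gamma$ be the standard Gaussian measure on $\R^n$. A \emph{quadratic} is a real polynomial of degree at most two. We put $\sgn t=1$ for $t\ge0$ and $\sgn t=-1$ otherwise, and write $D_p$ for the law of $(X,\sgn p(X))$ with $X\sim\gamma$. An \emph{$\eta$-corrupted sample} of size $N$ arises from $N$ independent draws from $D_p$ when an adversary, who sees these draws, replaces at most $\eta N$ of them by arbitrary points of $\R^n\times\{\pm1\}$. Neither $p$ nor $\eta$ is known to the learner.

Our subroutines act on weighted samples and use only the following property.

\begin{defi}
Let $\mathcal A$ be the family of intersections of two sets of the form $\{F>0\}$ or $\{F\ge0\}$, with polynomials $F$ of degree at most four. A finitely supported measure $\widehat D$ on $\R^n\times\{\pm1\}$ is \emph{$\eta$-close} to $p$ if
\[
 \bigl|\widehat D(A\times\{y\})-D_p(A\times\{y\})\bigr|\le\eta
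 \qquad\text{for all }A\in\mathcal A,\ y\in\{\pm1\}.
\]
\end{defi}

As is customary, we ignore the rounding of real numbers, and running times may depend polynomially on the bit length of the data.

\subsection{Exponential tilting and the spectral representation}
Call a quadratic $p$ \emph{oriented} if $\E_\gamma p\le0$ and $\mu:=\gamma(p>0)>0$. Unless $\sgn p$ is almost surely constant, one of $p$ and $-p$ is oriented. For oriented $p$ let $\nu:=\gamma(\,\cdot\mid p>0)$ be the law of the positive class.

The convex function $\lambda\mapsto\log\E_\gamma e^{\lambda p}$ has nonpositive slope at $0$ and tends to infinity at the right end of its domain. Its derivative therefore vanishes at some $\lambda\ge0$. For this $\lambda$ set
\begin{equation}\label{eq:tilt}
 Z:=\E_\gamma e^{\lambda p}\le1,\qquad G:=Z^{-1}e^{\lambda p}\gamma .
\end{equation}
Then $G$ is a Gaussian measure and $\E_Gp=0$. We always scale $p$ so that $\E_Gp^2=1$. This rescales $\lambda$ and leaves $G$ and $Z$ unchanged.

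In an orthonormal basis that diagonalizes the quadratic part of $p$, we have $G=\mathcal N(m,\Sigma)$ with $\Sigma=\operatorname{diag}(\sigma_i^2)$. The variables $z_i:=(x_i-m_i)/\sigma_i$ are independent and standard normal under $G$, and
\begin{equation}\label{eq:spectral}
 p=\sum_i\bigl(\alpha_i(z_i^2-1)+\beta_iz_i\bigr),\qquad
 2\sum_i\alpha_i^2+\sum_i\beta_i^2=1,\qquad |\alpha_1|\ge|\alpha_2|\ge\cdots .
\end{equation}
Since $\lambda p$ is the centred version of $\log(\mathrm dG/\mathrm d\gamma)$, we also have $\lambda p=\sum_iP_i$ with
\begin{equation}\label{eq:Pi}
 P_i:=\tfrac12\bigl(x_i^2-z_i^2+1-\sigma_i^2-m_i^2\bigr)=\tfrac12(\sigma_i^2-1)(z_i^2-1)+\sigma_im_iz_i .
\end{equation}
In particular,
\begin{equation}\label{eq:lambda}
 \lambda^2=\sum_i\Bigl(\tfrac12(\sigma_i^2-1)^2+\sigma_i^2m_i^2\Bigr).
\end{equation}

\par\smallskip\noindent\textbf{Notations.}\enspace
We write $\|u\|_G$ for the norm of $L^2(G)$ and $\dist_G$ for the corresponding distance. The set on which $\sgn p\ne\sgn q$ is $\Delta(p,q)$. The vector $\phi(x)$ lists the polynomials $x_i$, $(x_i^2-1)/\sqrt2$ and $x_ix_j$ for $i<j$, which are orthonormal under $\gamma$. Every quadratic can be written as $u=\E_\gamma u+\langle\vec u,\phi\rangle$. We abbreviate $\phi_\nu:=\E_\nu\phi$ and $\phi_G:=\E_G\phi$. The letters $c$ and $C$ denote positive constants that may change from line to line. They never depend on $n$, $p$, $\eta$ or $\eps$, and throughout $\eps\le1/2$.

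\section{Results in the regular case}\label{sec:regular}

In this section $K\ge1$ and $\rho\in(0,1)$ are fixed, and constants may depend on them.

\begin{defi}
An oriented quadratic is \emph{$(K,\rho)$-regular} if
\[
 \rho\le\sigma_i^2\le K\ \text{ for all }i,\qquad |m|\le K,\qquad \sum_{i\ge4}\alpha_i^2\ge\rho^2 .
\]
\end{defi}

The first two conditions restrict the tilt in each single direction, but not its total size. Thus $\lambda$ can be large, and the positive class can be very rare.

\begin{prop}[Two-sided margin bounds]\label{prop:margin}
Let $p$ be $(K,\rho)$-regular. For all quadratics $u$ and $r$ with $\|r\|_G\le c/(1+\lambda)$,
\begin{align}
 \int_{\Delta(p,p+r)}u^2\diff\gamma&\le C\,Z\,\|r\|_G\,\|u\|_G^2,\label{eq:upper}\\
 \int_{\Delta(p,p+r)}|p+r|\diff\gamma&\ge c\,Z\,\dist_G(r,\R p)^2 .\label{eq:lower}
\end{align}
\end{prop}

For $u=1$ and constant $r$, inequality \eqref{eq:upper} is a margin condition with exponent one. For general $u$ it says that the mistakes of a nearby classifier have bounded second moments. Inequality \eqref{eq:lower} says that the perceptron loss grows quadratically away from the ray through $p$.

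\begin{exa}[Both bounds need the spectral condition]
For $p=x_1x_2$ and a small constant $r=\delta$, the set $\Delta(p,p+r)$ has measure of order $\delta\log(1/\delta)$, so \eqref{eq:upper} fails. This is the rank-two obstruction of \cite{MR}. For $p=x_1$ and $r=\delta x_1x_2$, that set is $\{x_2<-1/\delta\}$ up to a null set, so \eqref{eq:lower} fails.
\end{exa}

\begin{thm}[Error bound, regular case]\label{thm:regular}
There is a randomized procedure \Fit{} that takes $\widehat D$ and $\eps$ and returns a list of quadratic threshold functions, in time polynomial in $n$, $1/\eps$ and the size of $\widehat D$. If $\widehat D$ is $\eta$-close to a $(K,\rho)$-regular $p$ and $\eta\ge\eps$, then with probability at least $1-\eps$ some $h$ in the list satisfies $\gamma(h\ne\sgn p)\le C\eta$.
\end{thm}

\section{Results in the general case}\label{sec:general}

A unit vector $v$ is \emph{$c$-informative} for an oriented $p$ if the laws of $\langle v,X\rangle+g$ for $X\sim\nu$ and for $X\sim\gamma$ are at total variation distance at least $c$. Here $g$ is an independent standard normal variable.

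\begin{prop}[Irregular targets expose a direction]\label{prop:direction}
There are absolute constants $K,\rho,c_0>0$ and a randomized procedure \Dir{} that takes $\widehat D$ and $\eps$, runs in polynomial time and returns a unit vector, with the following property. Let $p$ be oriented and not $(K,\rho)$-regular, and let $\widehat D$ be $\eta$-close to $p$ with $\eps\le\eta\le c_0\mu$. Then the output is $c_0$-informative with probability at least $c_0$.
\end{prop}

We use \Fit{} with these values of $K$ and $\rho$.

\par\smallskip\noindent\textbf{The classifier.}\enspace
Let $\widehat D$ be the empirical measure of the corrupted sample and let $T:=\lceil4c_0^{-3}\log(1/\eps)\rceil$. To classify a point $X$, start from the weight $w_0\equiv1$ and repeat the following for $t=0,\dots,T-1$.
\begin{enumerate}
\item Put $\omega_t:=\E_\gamma w_t$. The measure $\gamma_t:=w_t\gamma/\omega_t$ is Gaussian. Choose an affine bijection $S_t$ that maps it to $\gamma$, and let $\widehat D_t$ be the image of $w_t\widehat D/\omega_t$ under $S_t$.
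\item Run \Fit{} on $\widehat D_t$. Run it also with the labels exchanged, and negate those outputs. Let $\mathcal L_t$ consist of all outputs, composed with $S_t$, and the two constant classifiers.
\item Run \Dir{} on $\widehat D_t$, with the labels exchanged with probability $1/2$, and call the output $v_t$.
\item Draw a standard normal $g_t$, put $Y_t:=\langle v_t,S_tX\rangle+g_t$, and set
\[
 w_{t+1}(x):=w_t(x)\exp\Bigl(-\tfrac12\bigl(Y_t-\langle v_t,S_tx\rangle\bigr)^2\Bigr).
\]
\end{enumerate}
Finally, choose the member of $\bigcup_t\mathcal L_t$ with the smallest error under $w_T\widehat D$, and let $\widehat h(X)$ be its value at $X$. If at any time $\E_\gamma w_t<e^{-4T}$, stop and put $\widehat h(X):=1$.

\begin{thm}[Error bound, general case]\label{thm:main}
There is an absolute constant $C$ with the following property. Let $p$ be any quadratic on $\R^n$, let $\eps,\delta\in(0,1/2]$, and let the sample be $\eta$-corrupted, of size
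\[
 N\ge C\bigl(n^4+\log(1/\delta)\bigr)\eps^{-C}.
\]
The classifier $\widehat h$ can be evaluated in time polynomial in $N$. With probability at least $1-\delta$ over the sample,
\begin{equation}\label{eq:main}
 \prob\bigl(\widehat h(X)\ne\sgn p(X)\bigr)\le C(\eta+\eps),
\end{equation}
where the probability is over $X\sim\gamma$ and the random choices of the classifier.
\end{thm}

\begin{cor}[Agnostic learning]\label{cor:agnostic}
Let $(X,Y)$ have any law on $\R^n\times\{\pm1\}$ whose first marginal is a nondegenerate Gaussian, not known to the learner. Let $\opt:=\inf_p\prob(Y\ne\sgn p(X))$, the infimum being over all quadratics. In time polynomial in $n$, $1/\eps$ and $\log(1/\delta)$ one can, with probability at least $1-\delta$, learn a classifier with error at most $C\opt+\eps$.
\end{cor}

\begin{rem}
The order of \eqref{eq:main} in $\eta$ is optimal, because the adversary can erase the difference between two halfspaces at distance $\eta/2$. If the random choices are drawn once and then fixed, Markov's inequality gives, with probability $9/10$, a deterministic classifier with at most ten times the error bound. As in \cite{DKKLZ}, the classifier is not itself a quadratic threshold function. We have not tried to optimize $C$.
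\end{rem}

\section{Proof Strategy and Key Lemmas}\label{sec:proofs}

Sections~\ref{ssec:circles} and~\ref{ssec:window} bound the mass that a quadratic form puts near a level set. Section~\ref{ssec:moments} transfers these bounds to the positive class, and Section~\ref{ssec:margin} proves Proposition~\ref{prop:margin}. Theorem~\ref{thm:regular} is proved in Section~\ref{ssec:estimation}, Proposition~\ref{prop:direction} in Section~\ref{ssec:irregular}, and Theorem~\ref{thm:main} in Section~\ref{ssec:main}. We use the standard facts of Lemma~\ref{lem:facts} throughout.

\subsection{Reduction to random circles}\label{ssec:circles}
Let $z,z'$ be independent standard Gaussian vectors, let $\|\cdot\|$ be the $L^2$ norm, and put $z_\theta:=z\cos\theta+z'\sin\theta$. For every $\theta$, the vectors $z_\theta$ and $\partial_\theta z_\theta$ are independent and standard Gaussian. If $u$ is a quadratic, then $u(z_\theta)$ is a trigonometric polynomial of degree at most two. Put $u^\star:=\max_\theta|u(z_\theta)|$.

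A nonzero trigonometric polynomial of degree at most two has at most four zeros, counted with multiplicity. By interpolation, its maximum modulus is at most $C_a$ times its largest modulus at any five points whose mutual distances are at least $a$. Five equidistant points, hypercontractivity and Bernstein's inequality give
\begin{equation}\label{eq:star}
 \|u^\star\|_{L^k}\le Ck\|u\|\quad(k\ge2),\qquad |\partial_\theta u(z_\theta)|\le2u^\star .
\end{equation}
In particular $\E\exp(c\,u^\star/\|u\|)\le C$.

Let $R$ be a quadratic. Given $z_\theta$, the derivative $\partial_\theta R(z_\theta)$ is centred Gaussian with variance $|\nabla R(z_\theta)|^2$. Hence, for measurable $F\ge0$,
\begin{equation}\label{eq:rice}
 \E\bigl[F(z)|\nabla R(z)|\bigr]=\frac1{\sqrt{8\pi}}\,\E\int_0^{2\pi}F(z_\theta)\,|\partial_\theta R(z_\theta)|\diff\theta .
\end{equation}
On a circle on which $R$ is not constant, it takes each value at most four times. So for every circle and every interval $I$,
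\begin{equation}\label{eq:cross}
 \int_0^{2\pi}\ind\{R(z_\theta)\in I\}\,|\partial_\theta R(z_\theta)|\diff\theta\le4|I| .
\end{equation}

\subsection{Window estimates for quadratic forms}\label{ssec:window}
Part (ii) of the next lemma plays the role of the density bound $C/x$ in \cite{MR}. We need linear terms and a polynomial weight, so we give a different proof.

\begin{lem}\label{lem:window}
Let $R=\sum_i(a_i(z_i^2-1)+b_iz_i)$ and $t:=\|R\|$.
\begin{enumerate}
\item[\textup{(i)}] If $t=1$, then $\prob(0<R\le s)\ge cs$ for $0<s\le1$.
\item[\textup{(ii)}] If $|a_i|\le A$ for all $i$, where $A\ge1$, then for all $y\ge0$ and all quadratics $u$,
\[
 \E\bigl[u^2e^{-(R-y)}\ind\{R>y\}\bigr]\le\frac{C_A\|u\|^2}{1+t+y}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) By Lemma~\ref{lem:facts}(iii) and \eqref{eq:star}, with probability at least $c$ we have $R(z)\ge c$, $R(z')\le-c$ and $R^\star\le C$. Then $R(z_\theta)$ crosses $[0,c]$ at speed at most $2C$, so it spends time at least $\min(s,c)/(2C)$ in $(0,s]$. Take expectations.

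(ii) Let $\|u\|=1$. By summing over unit intervals, it suffices to show $\E[u^2\ind\{R\in I\}]\le C_A/(1+t+y)$ for $I=[y,y+1]$. The Cauchy--Schwarz and Chebyshev inequalities give the bound $C\min(1,t/y)$, which is enough if $t\le4A$.

Let $t>4A$. The function $|\nabla R|$ is $2A$-Lipschitz and $\E|\nabla R|^2\ge t^2$. Its variance is at most $4A^2$, so its mean is at least $0.86\,t$, and
\[
 \prob(|\nabla R|<t/2)\le e^{-t^2/(64A^2)} .
\]
By H\"older's inequality, this event contributes at most
\[
 \|u\|_{L^8}^2\,e^{-t^2/(256A^2)}\,\prob(R\ge y)^{1/2}\le Ce^{-t^2/(256A^2)}\min(1,t/y)\le\frac{C_A}{t+y}.
\]
By \eqref{eq:rice} and \eqref{eq:cross}, its complement contributes at most
\[
 \frac2t\,\E\bigl[u^2\ind\{R\in I\}|\nabla R|\bigr]\le\frac Ct\,\E\bigl[(u^\star)^2\ind\{R^\star\ge y\}\bigr]\le\frac Ct\min(1,t/y).\qedhere
\]
\end{proof}

\subsection{Moments of the positive class}\label{ssec:moments}
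We have $\mu=Z\,\E_G[e^{-\lambda p}\ind\{p>0\}]$. Lemma~\ref{lem:window}(i) with $s=1/(1+\lambda)$ shows that, for every oriented $p$,
\begin{equation}\label{eq:mulower}
 \mu\ge\frac{cZ}{1+\lambda}.
\end{equation}

\begin{lem}\label{lem:moments}
Let $p$ be oriented with $\sigma_i^2\le K$ for all $i$, and let $u$ be any quadratic. The following hold with constants depending on $K$, and in \textup{(iv)} also on $\rho$.
\begin{enumerate}
\item[\textup{(i)}] $\mu\le CZ/(1+\lambda)$ and $\E_\nu u^2\le C\|u\|_G^2$.
\item[\textup{(ii)}] $\langle\vec p,\phi_\nu\rangle=\E_\nu p-\E_\gamma p\ge c(1+\lambda)$.
\item[\textup{(iii)}] If also $|m|\le K$, then $\var_Gu\le C|\vec u|^2$, $\operatorname{Cov}_\nu\phi\preceq CI$ and $|\phi_\nu-\phi_G|\le C$.
\item[\textup{(iv)}] If in addition $\sigma_i^2\ge\rho$ for all $i$, then $|\vec u|^2\le C\var_Gu$ and $|\phi_\nu|\le C(1+\lambda)$.
\end{enumerate}
\end{lem}

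\begin{proof}
(i) We claim that $\int_{p>0}u^2\diff\gamma\le CZ\|u\|_G^2/(1+\lambda)$. This is trivial for $\lambda=0$. Otherwise it is Lemma~\ref{lem:window}(ii) with $R=\lambda p$ and $y=0$, which applies by \eqref{eq:Pi}. Now take $u=1$ for the first assertion, and divide by \eqref{eq:mulower} for the second.

(ii) By \eqref{eq:mulower}, $\nu\le C(1+\lambda)G$. The Carbery--Wright inequality gives $\nu(p\le s)\le C(1+\lambda)\sqrt s$, and hence $\E_\nu p\ge c(1+\lambda)^{-2}$. By \eqref{eq:Pi} and \eqref{eq:lambda},
\[
 -\lambda\,\E_\gamma p=\frac12\sum_i\Bigl(\frac{(\sigma_i^2-1)^2}{\sigma_i^2}+m_i^2+\frac{m_i^2}{\sigma_i^2}\Bigr)\ge\frac{\lambda^2}{2K}.
\]
So $-\E_\gamma p\ge\lambda/(2K)$, and we add the two bounds.

(iii), (iv) For $u=x^\top Ax+\langle b,x\rangle+u_0$ with symmetric $A$,
\[
 |\vec u|^2=2\|A\|_F^2+|b|^2,\qquad
 \var_Gu=2\|\Sigma^{1/2}A\Sigma^{1/2}\|_F^2+|\Sigma^{1/2}(b+2Am)|^2 .
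\]
This gives both comparisons of variances. Applying (i) to $u-\E_Gu$ yields $\E_\nu\langle\vec u,\phi-\phi_G\rangle^2\le C|\vec u|^2$, which proves the rest of (iii). Under the assumptions of (iv), equation \eqref{eq:lambda} gives $|\phi_G|^2=|m|^2+\frac12\|\Sigma-I+mm^\top\|_F^2\le C\lambda^2$.
\end{proof}

\subsection{Proof of the margin bounds}\label{ssec:margin}
We work in the coordinates $z$ of \eqref{eq:spectral}, so that expectations and norms refer to $G$. On $\Delta:=\Delta(p,p+r)$ we have $|p|\le|r|$.

\begin{proof}[Proof of \eqref{eq:upper}]
Split the indices into residue classes modulo four. Since the $|\alpha_i|$ decrease, the sum of $\alpha_i^2$ over each class is at least $\sum_{l\ge1}\alpha_{4l}^2\ge\rho^2/4$. From $|\nabla p|^2=\sum_i(2\alpha_iz_i+\beta_i)^2$ we obtain, for $s\ge0$,
\[
 \E e^{-s|\nabla p|^2}\le\prod_i(1+8s\alpha_i^2)^{-1/2}\le(1+2s\rho^2)^{-2}.
\]
Integration against $s^{1/2}\diff s$ gives $\E|\nabla p|^{-3}\le C$.

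Let $\Gamma:=\max_\theta|\nabla p(z_\theta)|^{-1}$. The maximum of a smooth periodic function is at most its mean plus its total variation. Apply this to $(\zeta+|\nabla p(z_\theta)|^2)^{-1}$ and let $\zeta\downarrow0$. The vector $\partial_\theta\nabla p(z_\theta)=2\operatorname{diag}(\alpha)\partial_\theta z_\theta$ is independent of $z_\theta$ and has expected norm at most $\sqrt2$. Therefore
\[
 \E\Gamma^2\le\E|\nabla p|^{-2}+C\,\E|\nabla p|^{-3}\le C .
\]
By \eqref{eq:tilt}, \eqref{eq:rice}, and \eqref{eq:cross} with $I=[-r^\star,r^\star]$,
\[
 \int_\Delta u^2\diff\gamma\le Z\,\E\bigl[u^2e^{\lambda|r|}\ind\{|p|\le|r|\}\bigr]
 \le CZ\,\E\bigl[\Gamma\,(u^\star)^2\,e^{\lambda r^\star}\,r^\star\bigr].
\]
Use H\"older's inequality with exponents $2,6,6,6$. As $\lambda\|r\|\le c$, the bounds \eqref{eq:star} give \eqref{eq:upper}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:lower}]
\emph{Step 1: sign alternation.} Write $p=Q+\ell$, with $Q$ even and $\ell$ linear. We claim that
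\begin{equation}\label{eq:alternate}
 \prob(sQ-|\ell|\ge c)\ge c\qquad\text{for }s=\pm1 .
\end{equation}
Rotate to coordinates $(y,w)\in\R\times\R^{n-1}$ in which $\ell$ is a multiple of $y$. Then $|\ell|\le|y|$ and
\[
 Q=a(y^2-1)+y\,\ell'(w)+Q'(w),
\]
where $\ell'$ is linear and $Q'$ is even and centred. The matrices of $Q$ and $Q'$ differ by a matrix of rank at most two. By the Eckart--Young theorem, $\|Q'\|^2\ge2\sum_{i\ge3}\alpha_i^2\ge\rho^2$. So for some constant $c_1\le1$ we have $sQ'\ge c_1$ with probability at least $c$. By the symmetry $w\mapsto-w$, for each $y$ at least half of this event satisfies $sy\ell'(w)\ge0$, and then
\[
 sQ-|\ell|\ge c_1+sa(y^2-1)-|y| .
\]
If $sa\le c_1/4$, the right-hand side is at least $c_1/2$ for $|y|\le c_1/4$. If $sa>c_1/4$, it is at least $c_1$ for $|y|\ge8/c_1$. This proves \eqref{eq:alternate}.

\emph{Step 2: circles with four zeros.} Put $d:=\dist_G(r,\R p)$ and $W:=p(z)r(z')-r(z)p(z')$. The polynomial $W$ has degree at most four, and $\E W^2=2d^2$. By \eqref{eq:alternate}, the event that $p(\pm z)\ge c$ and $p(\pm z')\le-c$ has probability at least $c$. By \eqref{eq:star} and the Carbery--Wright inequality, at least half of this probability remains if we also require
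\[
 p^\star\le C,\qquad r^\star\le C\|r\|,\qquad |W|\ge cd .
\]
Fix such a circle. The function $p(z_\theta)$ has a zero $\theta_j$ in each of the four quadrants, at distance at least $c$ from the multiples of $\pi/2$. It therefore changes sign at these points and has no other zeros. Let $b:=\max_j|r(z_{\theta_j})|\le C$.

The trigonometric polynomial $p(z)r(z_\theta)-r(z)p(z_\theta)$ vanishes at $0$, and its modulus is at most $Cb$ at each $\theta_j$. Its value at $\pi/2$ is $W$. Interpolation gives $|W|\le Cb$, so $b\ge cd$.

Take $j$ with $|r(z_{\theta_j})|=b$. Along the circle, $p+r$ is $C$-Lipschitz. Within distance $cb$ of $\theta_j$ it thus keeps its sign and has modulus at least $b/2$. On one side of $\theta_j$ the sign of $p$ is the opposite one, and there $|\lambda p|\le\lambda r^\star\le C$. Hence
\[
 \int_0^{2\pi}\bigl(|p+r|\,e^{-\lambda p}\ind_\Delta\bigr)(z_\theta)\diff\theta\ge cb^2\ge cd^2 .
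\]
Take expectations and multiply by $Z$.
\end{proof}

\subsection{Control of the estimation error}\label{ssec:estimation}
We use the routine \Trim{} of Lemma~\ref{lem:trim}. Let $\widehat\nu$ be the part of $\widehat D$ with label $+1$, normalized to a probability measure. If $\widehat D$ is $\eta$-close to $p$ and $\eta\le\mu/3$, then
\begin{equation}\label{eq:nuclose}
 |\widehat\nu(A)-\nu(A)|\le3\eta/\mu\qquad\text{for all }A\in\mathcal A .
\end{equation}
When the hypotheses of a procedure below fail, it is stopped at its time bound and its output is arbitrary.

\begin{lem}\label{lem:mean}
Let $p$ be oriented with $\max_i\sigma_i^2\le K$ and $|m|\le K$. Let $\theta\le1/256$ be a constant, and let $\widehat D$ be $\eta$-close to $p$ with $\eps\le\eta\le\theta\mu/3$. Then one can compute in polynomial time a vector $\widehat\phi$ with $|\widehat\phi-\phi_\nu|\le C_K\sqrt\theta$.
\end{lem}

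\begin{proof}
Put $b_0:=0$ and $b_{j+1}:=b_j+\Trim(\widehat\nu,\phi-b_j,\theta)$. By Lemma~\ref{lem:moments}(iii), the second moment matrix of $\phi-b_j$ under $\nu$ has norm at most $C+|b_j-\phi_\nu|^2$. Lemma~\ref{lem:trim} and \eqref{eq:nuclose} give
\[
 |b_{j+1}-\phi_\nu|\le8\sqrt\theta\,\bigl(\sqrt C+|b_j-\phi_\nu|\bigr)\le8\sqrt{C\theta}+\tfrac12|b_j-\phi_\nu| .
\]
By the Cauchy--Schwarz inequality, $|\phi_\nu|\le\mu^{-1/2}\le\eps^{-1/2}$. So $O(\log(1/(\eps\theta)))$ steps suffice.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
The list contains the constant $-1$, whose error is $\mu$. We may therefore assume $\eta\le c\mu$ for a small constant $c$. \Fit{} carries out the steps below for each candidate noise level $2^j\eps\le2$ and lists all classifiers it meets. At the cost of a factor two, we may assume that the candidate is $\eta$.

\emph{Step 1: coordinates and normalization.} Compute $\widehat\phi$ by Lemma~\ref{lem:mean}, with a small constant $\theta$. Identify each quadratic $u$ with its coefficient vector in the basis $\psi:=(1,\phi-\widehat\phi)$. Since $|\widehat\phi-\phi_G|\le C$, Lemma~\ref{lem:moments}(iii) and (iv) show that the Euclidean norm $|u|$ is equivalent to $\|u\|_G$. By parts (ii) and (iv) of that lemma, if $\theta$ is small enough, then
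\begin{equation}\label{eq:transversal}
 c|\widehat\phi|\le\langle\vec p,\widehat\phi\rangle\le C|\widehat\phi|,\qquad\widehat\phi\ne0 .
\end{equation}
So for a suitable constant $C_1$, the convex set
\[
 \mathcal S:=\bigl\{q:\ \langle\vec q,\widehat\phi\rangle=|\widehat\phi|,\ |q|\le C_1\bigr\}
\]
contains a multiple $\tilde p=tp$ with $c\le t\le C$.

Let $q\in\mathcal S$ and $r:=q-\tilde p$, so that $\langle\vec r,\widehat\phi\rangle=0$. Writing $r=sp+r'$, we get $|s|\le C\|r'\|_G$ from \eqref{eq:transversal}. Hence $\|r\|_G\le C\dist_G(r,\R p)$.

\emph{Step 2: growth of the loss.} The function
\[
 \Phi(q):=\E_\gamma\bigl[q_+-q\ind\{p>0\}\bigr]=\int_{\Delta(p,q)}|q|\diff\gamma
\]
is convex and vanishes at $\tilde p$. Let $\delta_0:=c/(1+\lambda)$, with $c$ so small that Proposition~\ref{prop:margin} applies to $r/t$ when $\|r\|_G\le\delta_0$. By \eqref{eq:lower} and convexity,
\begin{equation}\label{eq:growth}
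 \Phi(q)\ge cZ\,\|r\|_G\min(\|r\|_G,\delta_0)\qquad\text{for all }q=\tilde p+r\in\mathcal S .
\end{equation}
Moreover, $Z\delta_0\ge c\mu$ by Lemma~\ref{lem:moments}(i).

\emph{Step 3: the iteration.} Say that a quadratic threshold function $h$ has \emph{defect at most $e$} if
\[
 \int_{\{h\ne\sgn p\}}u^2\diff\gamma\le e\|u\|_G^2\qquad\text{for all quadratics }u .
\]
By Lemma~\ref{lem:moments}(i), the constant $h_0:=-1$ has defect at most $e_0:=C\mu$. Suppose that $h$ has defect at most $e$, where $\eta\le e\le e_0$. Let $\pi$ and $\widehat\pi$ be the restrictions of $D_p$ and $\widehat D$ to $\{y\ne h(x)\}$, and put
\[
 \chi:=\int y\psi(x)\diff\pi,\qquad \widehat\chi:=\Trim\bigl(\widehat\pi,\,y\psi(x),\,2\eta\bigr).
\]
The second moment matrix of $y\psi$ under $\pi$ has norm at most $Ce$, so Lemma~\ref{lem:trim} gives $|\widehat\chi-\chi|\le C\sqrt{\eta e}$. As $\chi=\E_\gamma[(\ind\{p>0\}-\ind\{h=1\})\psi]$, we have
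\[
 \widehat\Phi(q):=\E_\gamma\bigl[q_+-q\ind\{h=1\}\bigr]-\langle\widehat\chi,q\rangle=\Phi(q)-\langle\widehat\chi-\chi,q\rangle .
\]
The learner can sample subgradients of the convex function $\widehat\Phi$ by simulating $\gamma$, and their second moments are polynomial in $n/\eps$. The projected stochastic subgradient method~\cite{NJLS} therefore finds, in polynomial time, a point $q=\tilde p+r\in\mathcal S$ that minimizes $\widehat\Phi$ up to $\eps^2$. By Markov's inequality, its failure probability can be made any inverse polynomial. The next classifier is $\sgn q$.

Comparing $q$ with $\tilde p$ gives $\Phi(q)\le C\sqrt{\eta e}\,\|r\|_G+\eps^2$. If $\|r\|_G\ge\eps$, the term $\eps^2$ can be absorbed, and \eqref{eq:growth} yields
\[
 Z\min(\|r\|_G,\delta_0)\le C\sqrt{\eta e}.
\]
This also holds if $\|r\|_G<\eps$, because $Z\le1$. The right-hand side is at most $C\sqrt{\eta\mu}$, which is less than $Z\delta_0$ since $\eta\le c\mu$. Thus $\|r\|_G<\delta_0$ and $Z\|r\|_G\le C\sqrt{\eta e}$. By \eqref{eq:upper}, $\sgn q$ has defect at most $C_2\sqrt{\eta e}$ for a constant $C_2\ge1$.

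We may assume $C_2^2\eta\le e_0$. The sequence $e_{j+1}:=C_2\sqrt{\eta e_j}$ then stays in $[C_2^2\eta,e_0]$, and after $O(\log\log(4/\eps))$ steps it is at most $2C_2^2\eta$. Taking $u=1$ shows that the defect bounds the error.
\end{proof}

\subsection{The spectrum of irregular targets}\label{ssec:irregular}
Throughout this section $s:=200$. We first treat tilts that are large in a single direction.

\begin{lem}\label{lem:wide}
There is an absolute constant $K$ with the following property. If $p$ is oriented and $\max_i\sigma_i^2>K$ or $|m|>K$, then some positive semidefinite matrix $M$ of trace one satisfies $\nu(x^\top Mx\ge s^2)\ge1/2$.
\end{lem}

\begin{proof}
Suppose first that $\sigma_j^2>K_1$ for some $j$, where $K_1\ge8s^2$ is chosen below. Put
\[
 H:=\{i:\sigma_i^2\ge8s^2\},\qquad V:=\sum_{i\in H}(\sigma_i^2+m_i^2)\ge8s^2|H|,
\]
and define $M$ by $x^\top Mx=\frac12x_j^2+\frac1{2|H|}\sum_{i\in H}x_i^2$. On the event $E:=\{x^\top Mx<s^2\}$ we have $x_j^2<2s^2$ and $\sum_{i\in H}x_i^2\le V/4$. By \eqref{eq:Pi}, on $E$,
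\[
 y:=-\sum_{i\in H}P_i\ge\tfrac12\bigl(V-|H|-V/4\bigr)\ge V/4 .
\]
Under $G$, the remainder $R:=\sum_{i\notin H}P_i$ is independent of $(x_i)_{i\in H}$, and its eigenvalues are at most $4s^2$ in modulus. Also $\lambda p=R-y$, and $\lambda\le\|R\|_G+V$ by \eqref{eq:lambda}. We condition on $(x_i)_{i\in H}$ and use Lemma~\ref{lem:window}(ii), followed by \eqref{eq:mulower}:
\[
 \gamma(E,\ p>0)=Z\,\E_G\bigl[\ind_Ee^{-(R-y)}\ind\{R>y\}\bigr]
 \le\frac{CZ}{1+\lambda}\,G(x_j^2<2s^2)\le\frac{C\mu}{\sigma_j}.
\]
The constant is absolute. So for a large absolute $K_1$, the right-hand side is at most $\mu/2$.

Now suppose that $\sigma_i^2\le K_1$ for all $i$ and that $|m|>K$. Put $v:=m/|m|$. Lemma~\ref{lem:moments}(i) gives $\E_\nu\langle v,x-m\rangle^2\le C$. If $K\ge K_1$ is large enough, Chebyshev's inequality gives $\nu(\langle v,x\rangle\ge s)\ge1/2$, and we take $M=vv^\top$.
\end{proof}

We fix this $K$ and put $a:=\E_\nu x$ and $B:=\E_\nu xx^\top-I$.

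\begin{lem}\label{lem:flat}
There are absolute constants $\kappa,\rho>0$ with the following property. If $p$ is oriented, $\max_i\sigma_i^2\le K$, $|m|\le K$, $|a|\le\kappa$ and $\|B\|_{\mathrm{op}}\le\kappa$, then $p$ is $(K,\rho)$-regular.
\end{lem}

\begin{proof}
Let $\kappa\le1/4$. By Lemma~\ref{lem:moments}(i),
\[
 \tfrac12\le\var_\nu x_i\le\E_\nu(x_i-m_i)^2\le C\sigma_i^2 .
\]
So $\sigma_i^2\ge c$, and all parts of Lemma~\ref{lem:moments} hold with absolute constants.

Put $\tau^2:=\sum_{i\ge4}\alpha_i^2$, $p_2:=\sum_{i\ge4}\alpha_i(z_i^2-1)$ and $p_1:=p-p_2$. The quadratic part of $p_1$ has rank at most three, and $|\vec p_1|\le C$. Hence $|\langle\vec p_1,\phi_\nu\rangle|=|\E_\nu p_1-\E_\gamma p_1|\le C\kappa$. Also $|\vec p_2|\le C\tau$. Parts (ii) and (iv) of Lemma~\ref{lem:moments} give
\[
 c(1+\lambda)\le\langle\vec p,\phi_\nu\rangle\le C\kappa+C\tau(1+\lambda).
\]
For small $\kappa$ this bounds $\tau$ from below by an absolute constant.
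\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:direction}]
\Dir{} computes three unit vectors and returns one of them uniformly at random. For the first, it maximizes the concave function
\[
 M\mapsto\int\min(x^\top Mx,s^2)\diff\widehat\nu
\]
over positive semidefinite matrices of trace one, up to an additive error $1$. It then draws $\xi\sim\mathcal N(0,\widehat M)$, where $\widehat M$ is the maximizer, and takes $\xi/|\xi|$. For the other two, it computes $\widehat\phi$ by Lemma~\ref{lem:mean} and reads off estimates $\widehat a$ and $\widehat B$ of $a$ and $B$. It takes $\widehat a/|\widehat a|$ and an eigenvector of $\widehat B$ for an eigenvalue of largest modulus. We choose $\theta$ so that $C_K\sqrt\theta\le\kappa/8$, and we take $c_0\le\theta/3$. Write $Y:=\langle v,X\rangle+g$.

\emph{Case 1: $\max_i\sigma_i^2>K$ or $|m|>K$.} By \eqref{eq:nuclose}, replacing $\widehat\nu$ by $\nu$ changes the objective by at most $s^2/256$. Lemma~\ref{lem:wide} thus gives $\int\min(x^\top\widehat Mx,s^2)\diff\nu\ge s^2/3$, and so
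\[
 \nu(x^\top\widehat Mx\ge s^2/6)\ge1/6 .
\]
For a fixed $x$ in this set, $\langle\xi,x\rangle^2\ge s^2/6$ with probability at least $0.3$, while $|\xi|^2>10$ with probability at most $0.1$. So $v=\xi/|\xi|$ satisfies $|\langle v,x\rangle|\ge s/8$ with probability at least $0.2$. Consequently, with probability at least $1/60$ over $v$, we have $\nu(|\langle v,x\rangle|\ge s/8)\ge1/60$.

For such $v$, the event $|Y|\ge s/8$ has probability at least $1/120$ when $X\sim\nu$. When $X\sim\gamma$, its probability is at most $128/s^2<1/240$. Hence $v$ is $(1/240)$-informative.

\emph{Case 2: $\max_i\sigma_i^2\le K$ and $|m|\le K$.} As $p$ is not regular, Lemma~\ref{lem:flat} gives $|a|>\kappa$ or $\|B\|_{\mathrm{op}}>\kappa$. We have $|\widehat a-a|\le\kappa/4$ and $\|\widehat B-B\|_{\mathrm{op}}\le\kappa/4$. So one of the last two vectors satisfies $|\langle v,a\rangle|\ge\kappa/2$ or $|v^\top Bv|\ge\kappa/2$. That is, for $F=Y$ or $F=Y^2$, the means of $F$ under $\nu$ and $\gamma$ differ by at least $\kappa/2$.

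By Lemma~\ref{lem:moments}(i), $F$ has second moment at most $C$ under both laws. If $d$ is the total variation distance between the two laws of $Y$, the Cauchy--Schwarz inequality gives $\kappa/2\le C\sqrt d$. Hence $v$ is $c$-informative. Decreasing $c_0$ completes the proof.
\end{proof}

\subsection{Proof of the error bound}\label{ssec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: the sample.} Let $\widehat D^{\circ}$ be the empirical measure of the sample before corruption, and put $\zeta:=\eps e^{-4T}=\eps^{O(1)}$. Consider the sets $(A\cap A')\times\{y\}$, where $A\in\mathcal A$ and $A'$ is a sublevel set of a quadratic. They form a class of VC dimension $O(n^4)$. By the Vapnik--Chervonenkis inequality~\cite{DL}, with probability at least $1-\delta$ the measures $\widehat D^{\circ}$ and $D_p$ differ by at most $\zeta$ on every such set. We fix a sample with this property, together with its corruption.

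The measure $\Xi:=|\widehat D-\widehat D^{\circ}|$ has mass at most $2\eta$. Each $w_t$ has the form $e^{-F}$ with a quadratic $F\ge0$, and $w_t=\int_0^1\ind\{w_t>l\}\diff l$. Since $\mathcal A$ is invariant under affine bijections, it follows that $\widehat D_t$ is $\eta_t$-close to $p_t:=p\circ S_t^{-1}$ whenever $\omega_t\ge e^{-4T}$, where
\[
 \eta_t:=\eps+\frac1{\omega_t}\int w_t\diff\Xi .
\]
We define $\omega_T$, $\gamma_T$ and $\eta_T$ in the same way.

\emph{Step 2: the localization process.} Let $X\sim\gamma$. For the analysis, let the recursion continue even if $\omega_t<e^{-4T}$. Let $\mathcal F_t$ be generated by the $Y_j$ and the coins of \Fit{} and \Dir{} in the rounds $j<t$. By Bayes' formula, $X$ has conditional law $\gamma_t$ given $\mathcal F_t$ and the coins of round $t$. Hence the $Y_t$ are independent $\mathcal N(0,2)$ variables, and
\[
 \omega_{t+1}=2^{-1/2}e^{-Y_t^2/4}\,\omega_t .
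\]
So $\omega_t$ decreases, and $\omega_T=2^{-T/2}e^{-U/2}$ with a $\chi^2_T$ variable $U$. The event $\Omega:=\{\omega_T\ge e^{-4T}\}$ therefore satisfies
\[
 \prob(\Omega^c)\le\prob(U>6T)\le2^{T/2}e^{-3T/2}\le e^{-T}\le\eps .
\]
For fixed $x$, the ratio $w_t(x)/\omega_t$ is the likelihood of the observations given $X=x$, divided by their marginal likelihood. It is thus a martingale with mean one. Consequently, for every stopping time $\tau\le T$,
\begin{equation}\l�abel{eq:noise}
 \E\eta_\tau\le2\eta+\eps .
\end{equation}

\emph{Step 3: decay of the uncertainty.} Call round $t$ \emph{settled} if $\sgn p_t$ is almost surely constant, or if its oriented version is $(K,\rho)$-regular or has $c_0\mu<\eta_t$. Let $\tau$ be the first $t<T$ that is settled or has $\omega_t<e^{-4T}$, and put $\tau:=T$ if there is none. This is a stopping time, used only in the analysis.

Let $\pi_t:=\gamma_t(p\ge0)$ and $B_t:=\sqrt{\pi_t(1-\pi_t)}$. Given $\mathcal F_t$ and $v_t$, let $f_+$ and $f_-$ be the densities of $Y_t$ in the two classes. By Bayes' formula,
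\[
 \E[B_{t+1}\mid\mathcal F_t,v_t]=B_t\int\sqrt{f_+f_-}\le B_t\sqrt{1-d_{\mathrm{TV}}(f_+,f_-)^2}.
\]
On $\{\tau>t\}$, Proposition~\ref{prop:direction} shows that $v_t$ is $c_0$-informative with conditional probability at least $c_0/2$. The marginal density of $Y_t$ is a mixture of $f_+$ and $f_-$, so in that case $d_{\mathrm{TV}}(f_+,f_-)\ge c_0$. By induction,
\begin{equation}\label{eq:decay}
 \E\bigl[B_T\ind\{\tau=T\}\bigr]\le(1-c_0^3/4)^T\le\eps .
\end{equation}

\emph{Step 4: selection.} Write $\err_t(h):=\gamma_t(h\ne\sgn p)$, and let $\mathcal L_T$ consist of the two constants. Let $h^*$ minimize $\err_\tau$ over $\mathcal L_\tau$. If $\tau<T$ and $\omega_\tau\ge e^{-4T}$, then round $\tau$ is settled. In that case $\err_\tau(h^*)\le C\eta_\tau$ except with conditional probability $\eps$, either by Theorem~\ref{thm:regular} or because of the constant classifiers. If $\tau=T$, then $\err_\tau(h^*)\le\min(\pi_T,1-\pi_T)\le B_T$. By the tower property, \eqref{eq:noise} and \eqref{eq:decay},
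\[
 \E\err_T(h^*)=\prob\bigl(h^*(X)\ne\sgn p(X)\bigr)=\E\err_\tau(h^*)\le C(\eta+\eps).
\]
On $\Omega$, the error of any quadratic threshold function $h$ under $w_T\widehat D/\omega_T$ is within $2\eta_T$ of $\err_T(h)$. The classifier chosen at the end therefore has $\err_T$ at most $\err_T(h^*)+4\eta_T$. It is $\mathcal F_T$-measurable, so
\[
 \prob\bigl(\widehat h(X)\ne\sgn p(X)\bigr)\le\E\err_T(h^*)+4\,\E\eta_T+\prob(\Omega^c)\le C(\eta+\eps).
\]
There are $O(\log(1/\eps))$ rounds, and each takes time polynomial in $N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:agnostic}]
From polynomially many unlabelled points one obtains, with probability $1-\delta$, a Gaussian measure $\gamma'$ within total variation distance $\eps$ of the marginal~\cite{ABHLMP}. After an affine change of variables, $\gamma'=\gamma$. Choose $p$ with error at most $\opt+\eps$. The law of $(X,Y)$ is within $\opt+2\eps$ of $D_p$. By coupling and Hoeffding's inequality, a fresh sample is $(\opt+3\eps)$-corrupted with probability at least $1-\delta$. Theorem~\ref{thm:main} then gives error at most $C(\opt+4\eps)+\opt+2\eps$. It remains to rescale $\eps$ and $\delta$.
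\end{proof}

\section{Appendix}\label{sec:appendix}

\begin{lem}[Gaussian polynomials]\label{lem:facts}
Let $u\ne0$ be a polynomial of degree $d$ in a standard Gaussian vector, where $1\le d\le4$.
\begin{enumerate}
\item[\textup{(i)}] Hypercontractivity: $\|u\|_{L^k}\le(k-1)^{d/2}\|u\|$ for $k\ge2$.
\item[\textup{(ii)}] Carbery--Wright: $\prob(|u|\le t\|u\|)\le Ct^{1/d}$ for $t>0$.
\item[\textup{(iii)}] If $\E u=0$, then $\prob(u\ge c\|u\|)\ge c$.
\end{enumerate}
Moreover, an $L$-Lipschitz function $f$ satisfies $\var f\le L^2$ and $\prob(f\le\E f-t)\le e^{-t^2/(2L^2)}$.
\end{lem}

\begin{proof}
For (i), (ii) and the last assertion see \cite{Janson}, \cite{CW} and \cite{BLM}, respectively. By (i) and H\"older's inequality, $\E|u|\ge c\|u\|$. If $\E u=0$, then $\E u_+=\E|u|/2$, and the Paley--Zygmund inequality gives (iii).
\end{proof}

Let $\widehat\pi$ be a finitely supported measure and $\psi$ a map into a Euclidean space. Consider the measures $0\le\tilde\pi\le\widehat\pi$ for which $\widehat\pi-\tilde\pi$ has mass at most $\eta$. Among them, choose one that minimizes the largest eigenvalue of $\int\psi\psi^\top\diff\tilde\pi$ up to an additive error $\eps$. This is a semidefinite program. We put $\Trim(\widehat\pi,\psi,\eta):=\int\psi\diff\tilde\pi$.

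\begin{lem}[Spectral trimming, cf.\ \cite{DKKLMS,ZJS}]\label{lem:trim}
Let $\pi$ be a finite measure with $\int\psi\psi^\top\diff\pi\preceq VI$, where $V\ge\eps$. Suppose that $|\widehat\pi(A)-\pi(A)|\le\eta$ for all sets $A$ of the form $\{\psi^\top M\psi>t\}$ or $\{\langle u,\psi\rangle>t\}$. Then
\[
 \Bigl|\Trim(\widehat\pi,\psi,\eta)-\int\psi\diff\pi\Bigr|\le8\sqrt{\eta V}.
\]
\end{lem}

\begin{proof}
Fix a positive semidefinite $M$ of trace one and put $F:=\psi^\top M\psi$. Remove from $\widehat\pi$ the mass $\eta$ on which $F$ is largest, or all of $\widehat\pi$ if its mass is smaller. The remainder gives the set $\{F>t\}$ mass $(\widehat\pi(F>t)-\eta)_+\le\pi(F>t)$, so it integrates $F$ to at most $V$. By the minimax theorem, a single admissible measure achieves this for all $M$. The chosen measure therefore satisfies $\int\psi\psi^\top\diff\tilde\pi\preceq2VI$.

For a unit vector $u$, put $f:=\langle u,\psi\rangle$. By the closeness assumption and Chebyshev's inequality,
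\[
 |\tilde\pi(\pm f>t)-\pi(\pm f>t)|\le\min(2\eta,\,2V/t^2)\qquad\text{for }t>0 .
\]
For each sign, the integral of this bound over $t>0$ equals $4\sqrt{\eta V}$.
\end{proof}

\end{document}
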